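\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{main}{Main Theorem}
\newtheorem{thm}[main]{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{ex}{Example}
\newtheorem*{sie}{Siegel's Theorem}
\newtheorem*{jst}{The JST Theorem}
\newtheorem*{bos}{Boshernitzan's Criterion}
\newtheorem*{sub}{The Subspace Theorem}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\htp}{\mathcal{HTP}}
\newcommand{\biggy}{\mathbf{Big}}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title[Parallel Branches and Diophantine Prefixes]{Parallel Branches and the Decidability of $\exists\forall\exists$ and $\exists\exists\forall\exists$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
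Rojas proved that the Diophantine prefixes $\exists\forall\exists$ and $\exists\exists\forall\exists$ are decidable unless the underlying variety contains a family of rational curves. We study the inputs he had to exclude. Over the positive integers, we attach three dimensions to each input of $\exists\exists\forall\exists$ and show that every class defined by bounds on them is decidable, or equivalent to Hilbert's Tenth Problem in two or three unknowns, or equivalent to the halting problem. We reduce $\exists\forall\exists$ to $\exists\exists$ unless a certain real plane curve has two branches at a constant positive asymptotic distance, and this condition is sharp. Over $\Z$ no exceptional set is needed: $\exists^n\forall\exists$ is equivalent to $\exists^{n+1}$ for every $n$.
\end{abstract}

\maketitle

\section{Introduction}

We locate, in geometric terms, the source of undecidability in the sentences
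\begin{equation}\label{eq:S}
\exists u_1\cdots\exists u_n\ \forall x\ \exists y\quad f(u_1,\ldots,u_n,x,y)=0
\end{equation}
for $n=1$ and $n=2$. Here $f$ has integer coefficients, and the variables range over $\N=\{1,2,\ldots\}$ unless we say otherwise. We write $u=(u_1,\ldots,u_n)$ and $f_u(x,y)=f(u,x,y)$, and call $u$ a {\bf witness} if $\forall x\,\exists y\ f_u(x,y)=0$. For $n=1$ and $n=2$ we also name the leading variables $v$ and $(u,v)$.

Let $\htp_\N(n)$ and $\htp_\Z(n)$ denote Hilbert's Tenth Problem in $n$ unknowns over $\N$ and over $\Z$. For $g\in\Z[x,y]$, let $\biggy_{\N,2}(g)\in\N\cup\{0,\infty\}$ be the supremum of the coordinates of the zeros of $g$ in $\N^2$.

Matiyasevich and Robinson \cite{MR74} proved that \eqref{eq:S} is undecidable for $n=2$. Jones \cite{Jon81} conjectured that the case $n=1$ is decidable exactly if $\htp_\N(2)$ is. Rojas \cite{Roj00} decided both cases under the hypothesis that the zero set of $f$ contains no surface fibered in curves $f_u=0$ with a component of genus zero. From this he obtained his first main theorem, that the following cannot both hold:
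\begin{itemize}
\item[(R1)] $\biggy_{\N,2}$ is computable.
\item[(R2)] The case $n=2$ is decidable for those $f$ having such a surface over a curve with infinitely many points in $\N^2$.
\end{itemize}
He later placed the generic case of $\exists\forall\exists$, over $\N$ or $\Z$, in coNP, and asked for reductions of $\exists\forall\exists$ to $\exists\exists$ and of $\exists\exists\forall\exists$ to $\exists\exists\exists$ \cite{Roj01}. On the existential side, Sun and Xie have recently proved $\htp_\N(4)$ and $\htp_\Z(5)$ undecidable, as reported in \cite{Sun26a,Sun26b}.

We replace the genus by a finer invariant.

\begin{dfn}
A {\bf section} at $u\in\C^n$ is a polynomial $P\in\C[x]$ with $f_u(x,P(x))=0$ identically. All constants have degree $0$. Let $\Gamma_e$ be the set of $u\in\C^n$ having a section of degree at least $e$, and let $\delta_e(f)=\dim\Gamma_e$, where the empty set is given dimension $0$.
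\end{dfn}

The numbers $\delta_0\ge\delta_1\ge\delta_2$ are computable from $f$.

\begin{main}\label{m1}
Let $2\ge a_0\ge a_1\ge a_2\ge0$. Restricted to the $f\in\Z[u,v,x,y]$ with $\delta_e(f)\le a_e$ for $e=0,1,2$, the prefix $\exists\exists\forall\exists$ is
\begin{enumerate}
\item[(a)] decidable, if $a_0=0$;
\item[(b)] Turing equivalent to $\htp_\N(2)$, and also to $\biggy_{\N,2}$, if $a_0=1$ and $a_2=0$;
\item[(c)] Turing equivalent to $\htp_\N(3)$, if $a_0=2$, $a_1\le1$ and $a_2=0$;
\item[(d)] Turing equivalent to the halting problem in all other cases, that is, if $a_1=2$ or $a_2\ge1$.
\end{enumerate}
Moreover, {\rm(R2)} is false.
\end{main}

The graph of a section is a rational curve, so Rojas's hypothesis implies $\delta_0=0$. The inputs added in (b) and (c) therefore all lie in his exceptional set. The reductions in these two cases come from a more precise criterion, which involves real geometry.

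\begin{dfn}
We say that $f$ has {\bf parallel branches}, with {\bf separation} $c\in(0,\infty)$, if there are points $u^{(k)}\in[1,\infty)^n$ tending to infinity, with $f_{u^{(k)}}\ne0$, and real numbers $x_k,x_k'\to+\infty$ with $x_k'-x_k\to c$, such that each of $x_k,x_k'$ is a zero of some real section of degree at least $2$ at $u^{(k)}$.
\end{dfn}

This is a first-order condition over $\R$, so it can be tested.

\begin{main}\label{m2}
Given an oracle for $\htp_\N(2)$, one can decide \eqref{eq:S}, for any $n$, whenever $\delta_0(f)\le1$ and $f$ has no parallel branches. In particular, $\exists\forall\exists$ reduces to $\exists\exists$ for {\bf all} $f$ without parallel branches. No oracle is needed if $n=1$ and $\deg_y f=1$.

On the other hand, for each $\nu\in\N$, the prefix $\exists\forall\exists$ is undecidable for the polynomials $y-W(v,x)$ all of whose parallel branches have separation $1/\nu$.
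\end{main}

Parallel branches matter only because $y$ must be positive. Over $\Z$, both reductions sought by Rojas exist for every input, and the analogue of Jones's conjecture is true.

\begin{main}\label{m3}
Let all quantifiers range over $\Z$. From $f$ one can compute a polynomial in $\delta_0(f)+1$ unknowns which has an integral zero if and only if \eqref{eq:S} holds. Hence $\exists^n\forall\exists$ over $\Z$ is many-one equivalent to $\htp_\Z(n+1)$ for every $n$.
\end{main}

An effective form of Mordell's conjecture has recently been announced; see the account in \cite[\S2.1]{Cub26}. We have not checked it and do not use it. Together with \cite{BC70} and Lemma \ref{l:arcs} below, it would make $\htp_\N(2)$ decidable. Main Theorems \ref{m1}(b) and \ref{m2} would then need no oracle, and $\exists\forall\exists$ would be decidable over $\Z$.

The emphasis of this paper is on the reductions. The undecidability assertions show that they are sharp, and are proved by adapting the digit coding of \cite{MR74}.

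It is classical that an equation $g(x,y)=0$ solvable in $y$ for every integer $x$ has a section \cite{Sch82}. Our reductions need such a section to appear in short intervals, and to have a denominator bounded independently of the coefficients of $g$. Write $|g|_1$ for the sum of the absolute values of those coefficients.

\begin{thm}\label{t:unif}
From $d,r\in\N$ one can compute $C\in\N$ and a finite set $\cD\subset\N$ such that every nonzero $g\in\Z[x,y]$ of degree at most $d$ admits a $D\in\cD$ with the following property. Let $I\subseteq[1,X]$ be a closed interval whose length $L$ satisfies $L^r\ge C|g|_1X^d$, and let $a\in\Z$. Suppose that for each integer $x\equiv a\pmod D$ in $I$ we are given $y_x\in\Z$ with $g(x,y_x)=0$. Then one of the points $(x,y_x)$ lies on the graph of a section $P$ of $g$ with $DP\in\Z[x]$.
\end{thm}

Section 2 contains examples and three lemmas. We prove Theorem \ref{t:unif} in section 3, the reductions of Main Theorems \ref{m2} and \ref{m3} in section 4, and the remaining assertions in section 5. Section 6 states what is left open.

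\subsection{Results on Integral Points and Fractional Parts}
Besides the unsolvability of Hilbert's Tenth Problem \cite{Mat93}, we use four known theorems.

\begin{sie}[\cite{Sie29}]
An absolutely irreducible affine curve over $\Q$ has finitely many integral points if it has positive genus or at least three places at infinity. For plane curves of genus zero with at least three places at infinity, these points can be computed \cite{Pou93}.
\end{sie}

\begin{jst}[\cite{Jon81,Sch82,Tun87}]
The prefix $\forall\exists$ is decidable over $\N$. Thus one can test whether a given $u$ is a witness.
\end{jst}

\begin{bos}[a special case of \cite{Bos94}]
Let $\alpha(\tau)$ be a real algebraic function, defined for large $\tau$. If $|\alpha(\tau)-\psi(\tau)|/\log\tau\to\infty$ for every $\psi\in\Q[\tau]$, then the sequence $\alpha(k)$ is uniformly distributed modulo $1$.
\end{bos}

\begin{sub}[\cite{Schm80}]
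Let $L_1,\ldots,L_N$ be independent linear forms in $N$ variables with algebraic coefficients, and let $\varepsilon>0$. The nonzero $z\in\Z^N$ with $\prod_i|L_i(z)|<|z|^{-\varepsilon}$ lie in finitely many proper subspaces of $\Q^N$.
\end{sub}

Here $|z|$ is the maximum norm. We write $\|t\|$ for the distance from a real number $t$ to $\Z$.

\section{Geometric Preliminaries}

We freely use the standard algorithms for elimination, Zariski closure, irreducible decomposition, normalization and Puiseux expansion, and quantifier elimination over $\R$ \cite{BPR06}. In particular, a semialgebraic condition on one variable $\tau$ has a constant truth value beyond a computable bound.

Fix $d\ge\max(1,\deg f)$ and put $Z_0=\{u\in\C^n: f_u=0\}$. A polynomial $P$ is a section at $u$ exactly when $y-P(x)$ divides $f_u$. So for $u\notin Z_0$ there are at most $d$ sections, each of degree at most $d$. It follows that each $\Gamma_e$ is a computable constructible set containing $Z_0$.

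\begin{ex}
For $f=x^2y-ux-v$, every fiber has a rational component, but $\Gamma_0=\{(0,0)\}$. So even case {\rm(a)} of Main Theorem \ref{m1} contains inputs excluded in \cite{Roj00}.
\end{ex}

\begin{ex}
Every $f=y-W(v,x)$ is excluded in \cite{Roj00}. Parallel branches of such an $f$ are two unbounded real branches $x=\alpha(v)$ and $x=\beta(v)$ of $W=0$ with $\beta-\alpha\to c>0$, such as $\sqrt v$ and $\sqrt v+1$. They have the same leading term, so an edge polynomial of the Newton polygon of $W$ has a repeated nonzero root. Thus Main Theorem \ref{m2} decides $\exists v\,\forall x\ W(v,x)>0$, without an oracle, for generic $W$ of any given support.
\end{ex}

\begin{dfn}
An {\bf arc} is a sequence $\varphi(\tau_k)$, $k\in\N$, of points of $\Z^N$ of one of two kinds.
\begin{itemize}
\item {\bf Polynomial:} $\tau_k=k$, $K=\Q$ and $\varphi\in K[\tau]^N$.
\item {\bf Exponential:} $\tau_k=\omega^k$, where $\omega>1$ is a unit of norm $1$ in a real quadratic field $K$, and $\varphi\in K[\tau,\tau^{-1}]^N$.
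\end{itemize}
\end{dfn}

Each coordinate of an arc is constant or tends to $\pm\infty$. Any rational-valued sequence of either form has bounded denominators, and is periodic modulo each integer with a computable period. Restricting $k$ to an arithmetic progression turns an arc into an arc with the same field $K$.

The next lemma is an algorithmic form of well-known facts; compare \cite{Sil00,ABP09}.

\begin{lemma}\label{l:arcs}
Let $V\subseteq\C^N$ be a closed variety over $\Q$ of dimension at most $1$. With an oracle for $\htp_\N(2)$, one can compute finitely many arcs whose union is $V\cap\Z^N$. No oracle is needed if all curves in $V$ have genus zero.
\end{lemma}

\begin{proof}
Single points are constant arcs. The rational points of a component not defined over $\Q$ lie in its finite intersection with a conjugate. So assume that $V$ is an absolutely irreducible curve.

Suppose that $V$ has positive genus or at least three places at infinity. Choose an integral linear projection which is finite on $V$ and birational onto a plane curve $g=0$. This curve has the same genus and places at infinity, hence finitely many integral points. For $b=1,2,\ldots$, ask whether one of the four equations $g(\pm(x+b),\pm(y-1))=0$ is solvable in $\N^2$. The first negative answer bounds the abscissae of all integral points. We list these points and lift them to $V$. In genus zero we use \cite{Pou93} instead.

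Otherwise the normalization of $V$ is isomorphic over $\Q$ to the affine line, or to a conic $X^2-\Delta Y^2=m$ with nonzero integers $\Delta,m$. Its coordinates are integral over $\Q[V]$. After scaling them, we may assume that each nonsingular integral point of $V$ comes from an integral point of the normalization. The integral points of the line form three arcs. Those of the conic form a computable finite set if $\Delta$ is negative or a square. Otherwise they form finitely many computable orbits under a Pell unit, hence finitely many arcs. Map these arcs to $V$, keep the residue classes of $k$ on which the image is integral, and add the integral singular points.
\end{proof}

Signs are eventually constant along an arc. So the oracle tells us whether $V\cap\N^N$ is infinite, and lists it if it is finite. In particular it computes $\biggy_{\N,2}$. Conversely, $\biggy_{\N,2}(g)=0$ exactly when $g$ has no zero in $\N^2$. Hence
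\begin{equation}\label{eq:big}
\biggy_{\N,2}\text{ and }\htp_\N(2)\text{ are Turing equivalent.}
\end{equation}

Given an arc, call a real function $\alpha(\tau)$, algebraic over $\Q(\tau)$, {\bf tame} if $\alpha-\psi$ is bounded as $\tau\to+\infty$ for some $\psi\in K[\tau]$. This can be read off from the Puiseux expansion of $\alpha$. The exponential case of the next lemma follows a method of Corvaja and Zannier \cite{CZ98}.

\begin{lemma}\label{l:avoid}
Suppose that $\alpha$ is not tame. In the exponential case, suppose also that its expansion at infinity has only integral exponents. Then for each $\theta>0$, the $k$ with $\|\alpha(\tau_k)\|\le\tau_k^{-\theta}$ have density zero.
\end{lemma}

\begin{proof}
In the polynomial case, $|\alpha-\psi|$ grows like a positive power of $\tau$ for every $\psi\in\Q[\tau]$, and Boshernitzan's Criterion applies.

In the exponential case, write $\alpha=\sum_{e=0}^Ec_e\tau^e+O(\tau^{-1})$ with real algebraic $c_e$, and assume $\theta\le1$. Suppose that $|\alpha(\omega^k)-t|\le\omega^{-\theta k}$, with $t=t(k)\in\Z$, for infinitely many $k$. Write $\omega^{ek}=a_e+b_e\omega$ with $a_e,b_e\in\Z$, so that $\omega^{-ek}=a_e+b_e\omega^{-1}$. Consider the vector $z=(t,a_0,a_1,b_1,\ldots,a_E,b_E)$ with $a_0=1$, and the independent forms
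\[
t-c_0a_0-\sum_{e=1}^Ec_e(a_e+b_e\omega),\qquad a_0,\qquad a_e+b_e\omega^{\pm1}\quad(1\le e\le E).
\]
Their product at $z$ is $O(\omega^{-\theta k})$, while $|z|=O(\omega^{Ek})$. By the Subspace Theorem, infinitely many of the $z$ satisfy one nontrivial rational linear relation. It can be written as $\lambda t=\sum_{|e|\le E}\gamma_e\omega^{ek}$, with $\lambda\in\Q$ and $\gamma_e\in K$ not all zero. A nonzero Laurent polynomial has finitely many roots, so $\lambda\ne0$. Comparing growth gives $c_e=\gamma_e/\lambda\in K$ for all $e\ge1$. Thus $\alpha$ is tame, a contradiction.
\end{proof}

The last lemma is in the spirit of the relation-combining theorem of \cite{MR75}.

\begin{lemma}\label{l:one}
From a closed variety $V\subseteq\C^N$ over $\Q$ of dimension at most $m$, one can compute a polynomial in $m+1$ unknowns which has an integral zero if and only if $V\cap\Z^N\neq\emptyset$.
\end{lemma}

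\begin{proof}
Noether normalization gives an integral linear map $\pi:\C^N\to\C^m$ which is finite on $V$. Write $t=\pi(y)$. Choose an integer $E\ge2$ such that each $Ey_i$ satisfies a monic equation over $\Z[t]$ on $V$. Put $\Phi(y)=\sum_{i=1}^Ny_i^{E^i}$.

If $y\in E^{-1}\Z^N$ and $\Phi(y)\in\Z$, then $y\in\Z^N$. Indeed, at any prime, a term of $\Phi(y)$ with negative valuation has valuation $-E^ie_i$ with $1\le e_i<E$. These numbers are distinct, so such terms cannot cancel.

For $t\in\Z^m$, the fiber $V_t$ is finite and Galois stable, and its coordinates are bounded by a polynomial in $t$. For $y,y'\in V_t$, the number $E(y_i-y_i')$ is an algebraic integer of bounded degree, so it is zero or has norm at least $1$ in absolute value. We can therefore compute a power $R(t)$ of $2+\sum t_j^2$ such that
\[
|\Phi(y)-\Phi(y')|\le R,\qquad\text{and}\qquad y_i=y_i'\ \text{ or }\ R^{-1}\le|y_i-y_i'|\le R .
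\]
Put $T=NR^2+1$ and $h(y)=\Phi(y)+E\sum_{i=1}^NT(\pi(y))^iy_i\in\Z[y]$. If $j$ is the last index at which $y,y'\in V_t$ differ, then
\[
|h(y)-h(y')|\ge E\,(T^j/R-NRT^{j-1})>0 .
\]
So $h$ is injective on $V_t$. If $y\in V_t$ and $h(y)\in\Z$, then $y$ is fixed by the Galois group. Hence $y\in E^{-1}\Z^N$, so $\Phi(y)\in\Z$, so $y\in\Z^N$.

Thus $V$ has an integral point exactly when $(\pi,h)(V)\subseteq\C^{m+1}$ has one. This image is closed, because $\pi$ is finite on $V$. Take the sum of the squares of integral polynomials defining it.
\end{proof}

\section{The Proof of Theorem \ref{t:unif}}

We use divided differences, as in D\"orge's proof of Hilbert's irreducibility theorem \cite{Dor27}. Put
\[
M=d(dr+1),\qquad D_0=1,\qquad D_{i+1}=M!\,D_i^d,
\]
\[
\cD=\{D_0,\ldots,D_d\},\qquad C=2\,M!\,\bigl(8(d^2+1)MD_d\bigr)^r .
\]
Let $\Sigma_i$ be the set of sections $P$ of $g$ with $D_iP\in\Z[x]$. The sets $\Sigma_0\subseteq\cdots\subseteq\Sigma_{d+1}$ have at most $d$ elements, so $\Sigma_i=\Sigma_{i+1}$ for some $i\le d$. Take $D=D_i$. It now suffices to find a section with $M!\,D^dP\in\Z[x]$ through one of the given points.

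Let $A(x)$ be the leading coefficient of $g$ in $y$. Let $\tilde g$ be the product of the distinct irreducible factors of $g$ that involve $y$. At most $d+d(d-1)=d^2$ complex numbers $x$ are zeros of $A$ or give $\tilde g(x,\cdot)$ a multiple root. Cut $I$ into $d^2+1$ equal parts. One of the open discs having these parts as diameters contains no such number. Let $x_0$ be its center and $4\rho$ its radius. Then $\rho=L/(8(d^2+1))$, so
\[
\rho^r\ge2\,M!\,(MD)^r|g|_1X^d,\qquad\text{and in particular }\rho\ge MD .
\]

On this disc the roots of $g(x,\cdot)$ are given by at most $d$ holomorphic functions. For $|x-x_0|\le2\rho$ we have $|x|\le X$. We also have $|A(x)|\ge1$, since $A$ has integer coefficients and no zero within distance $1$ of $x$. So each root function $\phi$ satisfies $|\phi|\le|g|_1X^d$ there. Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
\frac{|\phi^{(r)}(x)|}{r!}\le\frac{|g|_1X^d}{\rho^r}<\frac1{M!\,D^r}\qquad(|x-x_0|\le\rho).
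\end{equation}

Take $M$ consecutive members of the class $a\bmod D$ in $[x_0-\rho,x_0+\rho]$. For $dr+1$ of them, which we call nodes, $y_x=\phi(x)$ with the same $\phi$. The product of the differences between one node and $j$ others divides $M!\,D^j$. So the divided difference of $\phi$ at any $r+1$ nodes lies in $(M!\,D^r)^{-1}\Z$. It is also an average of values of $\phi^{(r)}/r!$, so it vanishes by \eqref{eq:cauchy}.

Hence a single polynomial $P$ of degree less than $r$ takes the value $y_x$ at every node. The polynomial $g(x,P(x))$ has degree at most $dr$ and has $dr+1$ zeros, so $P$ is a section. Then $\deg P\le d$, and Lagrange interpolation at $d+1$ nodes gives $M!\,D^dP\in\Z[x]$. \qed

\section{Eliminating the Universal Quantifier}

We begin over $\Z$, where Theorem \ref{t:unif} applies directly.

\begin{proof}[Proof of Main Theorem \ref{m3}]
Apply Theorem \ref{t:unif} with $r=d+1$, and let $E$ be a common multiple of the elements of $\cD$. We claim that $u\in\Z^n\setminus Z_0$ is a witness if and only if, for each $a\in\{1,\ldots,E\}$, there is a section $P_a$ at $u$ with $EP_a\in\Z[x]$ and $P_a(a)\in\Z$.

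The condition is sufficient, because $P_a$ is then integral on the whole class $a\bmod E$. Conversely, let $u$ be a witness. Apply the theorem to $g=f_u$ and $I=[1,X]$ with $X$ large. It gives a section $P$ with $DP\in\Z[x]$ which is integral at some $x\equiv a\pmod D$, and hence at $a$.

Consider the complex tuples $(u,Q_1,\ldots,Q_E,z_1,\ldots,z_E)$ in which $u\notin Z_0$, each $Q_a/E$ is a section at $u$, and $Q_a(a)=Ez_a$. Here a polynomial stands for its $d+1$ coefficients. This set has finite fibers over $\Gamma_0$. Let $V$ be the union of its Zariski closure with $Z_0\times\{0\}$. Then $\dim V\le\delta_0(f)$, and the equations on the $Q_a$ and $z_a$ hold throughout $V$. So $V$ has an integral point exactly when there is a witness. Now use Lemma \ref{l:one}.

For the reverse reduction, take $f$ independent of $x$.
\end{proof}

Over $\N$, a section helps only where it is positive. The remaining values of $x$ may be served by other components of $f_u=0$, and we must keep track of them.

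\begin{prop}\label{p:main}
With an oracle for $\htp_\N(2)$, one can decide \eqref{eq:S} whenever $\delta_1(f)\le1$, $f$ has no parallel branches, and
\begin{equation}\tag{$*$}
\text{no $(u,y)\in\N^{n+1}$ makes $f(u,x,y)$ vanish identically in $x$.}
\end{equation}
\end{prop}

\begin{proof}
By $(*)$, for $u\in\N^n$ we have $f_u\ne0$, and no constant section at $u$ lies in $\N$.

\smallskip\noindent{\bf Step 1: Distances between zeros.}
For $u\in\R^n\setminus Z_0$, let $Y(u)$ consist of $1$ and the real zeros of the nonconstant real sections at $u$. Since $\delta_1\le1$, the semialgebraic set
\[
\{(|u|,|x-x'|):u\in\R^n\setminus Z_0,\ x,x'\in Y(u)\}\subset\R^2
\]
has dimension at most $1$. Over large $|u|$ it is thus a finite union of graphs of algebraic functions. So there are $\kappa,B,s_0\in\N$ such that, for $|u|\ge s_0$ and $x,x'\in Y(u)$,
\begin{equation}\label{eq:gap}
|x-x'|\le B\qquad\text{or}\qquad|u|^{1/\kappa}\le|x-x'|\le|u|^\kappa .
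\end{equation}
We find them by search, using quantifier elimination. Let $C$ and $\cD$ be given by Theorem \ref{t:unif} for $r=\kappa d(\kappa+1)+1$.

\smallskip\noindent{\bf Step 2: Configurations.}
Fix $D\in\cD$. Given $Q_1,\ldots,Q_d\in\Z[x]$ and a class $a\bmod D$, put
\[
G_a=\{x\in[1,\infty):Q_i(x)\le0\text{ for every $i$ with }D\mid Q_i(a)\}.
\]
The connected components of the sets $G_a$ are the {\bf gaps}. Call $x\in\N$ {\bf uncovered} if no $Q_i(x)/D$ lies in $\N$. Equivalently, $x\in G_a$ for the class $a$ of $x$. A {\bf configuration of length $l$} is an integral tuple $(u,Q_1,\ldots,Q_d,x_1,y_1,\ldots,x_l,y_l)$ such that
\begin{enumerate}
\item[(i)] $u\in\N^n$, and the $Q_i/D$ are nonconstant sections at $u$, not necessarily distinct;
\item[(ii)] every gap has length at most $B$;
\item[(iii)] the $x_j$ are distinct and uncovered, $y_j\in\N$, and $f(u,x_j,y_j)=0$.
\end{enumerate}
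The endpoints of the gaps lie in $Y(u)$, which has at most $d^2+1$ elements. Hence
\begin{equation}\label{eq:len}
l\le D(d^2+1)(B+1).
\end{equation}

We claim that every witness $u$ with $s=|u|$ above a computable bound belongs to a configuration of length $0$, for some $D\in\cD$. Take the $D$ that Theorem \ref{t:unif} assigns to $f_u$. Form the sets $G_a$ from all nonconstant sections $P$ with $DP\in\Z[x]$. Suppose that some $G_a$ has a component longer than $B$, possibly unbounded. By \eqref{eq:gap}, for $s\ge\max(s_0,B)$ it contains an interval $I\subseteq[1,3s^\kappa]$ of length $L=s^{1/\kappa}$. Since $|f_u|_1\le|f|_1s^d$, we have $L^r\ge C|f_u|_1(3s^\kappa)^d$ for large $s$.

As $u$ is a witness, we may apply Theorem \ref{t:unif} with all $y_x\in\N$. We get a section $P$ with $DP\in\Z[x]$ and $P(x)\in\N$ for some $x\equiv a\pmod D$ in $I$. It is nonconstant by $(*)$, and this contradicts $x\in G_a$. So (ii) holds. In particular the list of sections is nonempty, and the claim follows.

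The finitely many smaller $u$ are tested by the JST Theorem. The configurations of length $0$ lie in the closure of the set of complex $(u,Q_1,\ldots,Q_d)$ with $u\notin Z_0$ and all $Q_i/D$ nonconstant sections. This closure has dimension at most $\delta_1\le1$.

It therefore suffices to give, for each $D$, a procedure $\mathrm{Search}(V,l)$ as follows. Its input is a closed variety $V$ over $\Q$, of dimension at most $1$, in the space of tuples of length $l$. It always halts. It reports success only if a witness exists, and it does report success if some configuration in $V$ has a witness as its $u$.

\smallskip\noindent{\bf Step 3: Preparing an arc.}
The procedure splits the integral points of $V$ into arcs by Lemma \ref{l:arcs} and treats each in turn. If $u$ is constant on an arc, we test it directly. Otherwise $|u|\to\infty$. To {\bf refine} an arc is to split $k$ into residue classes and to remove finitely many terms, testing the $u$ of each removed term directly. We report success whenever a direct test finds a witness.

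Refine so that the $Q_i$ are constant modulo $D$, as are the $x_j$. Being a configuration is then a semialgebraic condition on $\tau_k$. After refining, it holds for all terms or for none, and in the latter case we discard the arc. Refining again, we may assume that the degrees of the $Q_i$ are constant and that the gaps form a fixed list of intervals $[\alpha(\tau_k),\beta(\tau_k)]$. Each endpoint is an algebraic function, and is either identically $1$ or a zero of a fixed $Q_i$. On an exponential arc, passing to residue classes replaces $\tau$ by $\omega^j\tau^q$. So we may also assume that the expansions of all endpoints have integral exponents. Further refinement does not affect tameness.

Since $\beta-\alpha$ is bounded, either both endpoints of a gap are tame or neither is. Consider a tame gap of $G_a$, with $\alpha-\psi$ bounded and $\psi=\sum_{e\ge1}c_e\tau^e\in K[\tau]$. In the exponential case, add $\sum c_e'\tau^{-e}$ to $\psi$, where $c_e'$ is the conjugate of $c_e$. In both cases $\psi(\tau_k)$ is now rational. After refining and subtracting a constant, $\psi(\tau_k)\in D\Z$.

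The functions $\alpha-\psi$ and $\beta-\psi$ are bounded and algebraic. So, after one more refinement, the integers $\equiv a\pmod D$ in the gap are the numbers $\psi(\tau_k)+j$, where $j$ runs over a computable finite set independent of $k$. (This is the idea of Runge's method.) Call these sequences the {\bf tame points} of the arc. We may assume that each of them agrees with a given $x_j$ for all $k$ or for none.

\smallskip\noindent{\bf Step 4: The recursion.}
There are two cases.

{\bf Case I: some tame point $x(\tau_k)$ is not among $x_1,\ldots,x_l$.} Append it to the arc as a new coordinate. The Zariski closure $V_1$ of the resulting arc is an irreducible curve of genus zero over $\Q$. If $f(u,x,y)$ vanishes on $V_1\times\C$, put $V'=V_1\times\{1\}$. Otherwise let $V'$ be its zero set in $V_1\times\C$. Then $\dim V'\le1$. Every configuration on the arc whose $u$ is a witness extends to a configuration of length $l+1$ in $V'$. Call $\mathrm{Search}(V',l+1)$.

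{\bf Case II: all tame points are among $x_1,\ldots,x_l$.} Report success. To justify this, consider a gap $[\alpha,\beta]$ which is not tame. Bounded functions are tame. So is the zero of a linear $Q_i$, because it lies in $K(\tau)$. Hence $\alpha$ and $\beta$ tend to $+\infty$ and are zeros of sections of degree at least $2$. The bounded algebraic function $\beta-\alpha$ has a limit, and this limit is $0$ because there are no parallel branches. Thus $\beta-\alpha\le\tau^{-\theta}$ for some $\theta>0$ and all large $\tau$.

By Lemma \ref{l:avoid}, the $k$ for which this gap contains an integer have density zero. There are finitely many gaps, so for some $k$ only tame gaps contain integers. For that $k$, every uncovered integer is one of the $x_j$, and $u$ is a witness by (iii).

Each call makes finitely many further calls, and their depth is bounded by \eqref{eq:len}. So the procedure halts and has the required properties.
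\end{proof}

\begin{proof}[Proof of Main Theorem \ref{m2}, first part]
The set of complex $(u,y)$ for which $f$ vanishes identically in $x$ is the union of $Z_0\times\C$ and a set with finite fibers over $\Gamma_0$. Both $Z_0$ and the closure of the latter set have dimension at most $\delta_0\le1$. So Lemma \ref{l:arcs} decides $(*)$. If $(*)$ fails, then \eqref{eq:S} is true. Otherwise we apply Proposition \ref{p:main}.

Let $n=1$ and $\deg_yf=1$. Then $Z_0$ is finite, and each $v\notin Z_0$ has at most one section. So the curves used to test $(*)$, and those in the initial calls of $\mathrm{Search}$, are birational to the $v$-axis. In Case I, each curve in $V'$ is a line or is birational to $V_1$. All these curves have genus zero, so no oracle is needed.
\end{proof}

\section{The Proof of Main Theorem \ref{m1}}

We first construct undecidable families, coding a solution of a Diophantine equation by the digits of an integer, as in \cite{MR74}. All implied constants below are computable from the data.

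For $z=(z_0,\ldots,z_{m-1})$ put $w_k=\sum_{i+j=k}z_iz_j$. Consider finite systems $\mathcal E$ of equations
\[
\ell(z)=\lambda+\sum_{i=0}^{m-1}\lambda_iz_i+\sum_{k=0}^{2m-2}\mu_kw_k=0
\]
with integer coefficients, one of which is $z_{m-1}=1$. The halting problem reduces to their solvability in $\Z^m$. Indeed, it reduces to systems of quadratic equations in integers $h_1,\ldots,h_t$ \cite{Mat93}, and we may assume that $h_t=1$ is one of the equations. Put $m=2^t+1$ and $z_{2^i}=h_i$, and require the other $z_j$ to vanish. Then $w_{2^i+2^j}$ equals $2h_ih_j$ for $i\ne j$ and $h_i^2$ for $i=j$.

For integers $b\ge2$ and $c$, put
\[
\sigma_i=\frac c{b^{3i+3}}\quad(0\le i<m),\qquad
\theta_\ell=\frac\lambda{b^3}+\sum_i\frac{\lambda_ic}{b^{3i+3}}+\sum_k\frac{\mu_kc^2}{b^{3k+3}}\quad(\ell\in\mathcal E).
\]

\begin{lemma}\label{l:digits}
If $z$ solves $\mathcal E$ and $c=\sum z_ib^{3i}$, then $\|\sigma_i\|=O(b^{-3})$ and $\|\theta_\ell\|=O(b^{-6})$ as $b\to\infty$. Conversely, one can compute $b_0$ from $\mathcal E$ such that $\mathcal E$ is solvable if some integers $b\ge b_0$ and $c$ satisfy
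\[
2|c|<b^{3m},\qquad\|\sigma_i\|\le2b^{-2},\qquad\|\theta_\ell\|\le\tfrac23b^{-3}\qquad\text{for all }i,\ell .
\]
\end{lemma}

\begin{proof}
If $c=\sum z_ib^{3i}$ with all $|z_i|\le H$, where $H\ge1$, then $c^2=\sum w_kb^{3k}$ and
\[
\sigma_i\equiv z_ib^{-3}+O(Hb^{-6}),\qquad\theta_\ell\equiv\ell(z)b^{-3}+O(H^2b^{-6})\pmod1 .
\]
This gives the first assertion.

For the second, let $c_i$ be a residue of $c$ modulo $b^{3i}$ of least absolute value. Then $c_0=0$, $c_m=c$ and $|c_{i+1}|\le2b^{3i+1}$. The integers $z_i=(c_{i+1}-c_i)/b^{3i}$ satisfy $c=\sum z_ib^{3i}$ and $|z_i|\le3b$. Take $H=3b$. Since $\ell(z)=O(b^2)$, we get $\|\theta_\ell\|=|\ell(z)|b^{-3}+O(b^{-4})$ for large $b$. Hence the integer $\ell(z)$ is $0$.
\end{proof}

We convert such inequalities into universal statements by the following remark. For $0<\varepsilon<\frac12$,
\begin{equation}\label{eq:int}
\|\theta\|<\varepsilon\iff[\theta+\varepsilon,\theta+1-\varepsilon]\text{ contains no integer.}
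\end{equation}

\smallskip\noindent{\bf Lines over a surface.}
By Lemma \ref{l:digits}, $\mathcal E$ is solvable exactly when some $b\ge b_0$ and $c\in\N$ satisfy
\[
2c<b^{3m},\qquad\|\sigma_i\|<b^{-2},\qquad\|\theta_\ell\|<\tfrac12b^{-3}.
\]
This remains true if $b$ is confined to an infinite arithmetic progression. Each condition says that an interval contains no element of $\N$. For the first, use $[0,2c-b^{3m}+1]$, which may be empty. For the others, use \eqref{eq:int} and shift the interval into $(0,\infty)$ by a fixed integral multiple of $c^2$.

List the intervals as $[\alpha_j,\beta_j]$ for $1\le j\le q$, repeating one if necessary to make $q$ odd. Put $b=q(u+b_0)+1$, $c=v$, $A=2b^{6m}$ and $X_j=(x-j+q)/q$. Then $A\alpha_j,A\beta_j\in\Z[u,v]$, and $A$ is prime to $q$. Define
\begin{equation}\label{eq:lines}
f=q^{2q}\prod_{j=1}^q\bigl(y-A(\alpha_j-X_j)\bigr)\bigl(y-A(X_j-\beta_j)\bigr)\in\Z[u,v,x,y].
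\end{equation}
The two roots $y$ with index $j$ are integers exactly when $x\equiv j\pmod q$. On that class $X_j$ runs through $\N$, and one of the two roots is positive exactly when $X_j\notin[\alpha_j,\beta_j]$. So $f$ has a witness if and only if $\mathcal E$ is solvable. Every complex fiber of $f$ is a finite union of lines, so $\Gamma_2=\emptyset$.

\smallskip\noindent{\bf Parallel branches over a line.}
We now code both $b$ and $c$ by the single integer $v=b^p+c$. Fix a prime $p\ge9m+6$, and put $R=(2p)!$ and $\xi=v^{1/p}$. Suppose that $R\mid b$ and $|c|\le b^{3m}$. The binomial series gives
\[
\xi^j=b^j+\frac jp\,c\,b^{j-p}+\frac{j(j-p)}{2p^2}\,c^2b^{j-2p}+O(|c|^3b^{j-3p}).
\]
So for $1\le s\le6m$ we have, modulo $1$,
\[
\frac p{p-s}\,\xi^{p-s}\equiv\frac c{b^s}+O(b^{-6}),\qquad
\frac{2p^2}{(2p-s)(p-s)}\,\xi^{2p-s}\equiv\frac{c^2}{b^s}+O(b^{-6}).
\]
The omitted terms with positive powers of $b$ are integers because $R\mid b$. Also $\xi^{-3}=b^{-3}+O(b^{-6})$. Substituting these three expressions gives $\sigma_i^*,\theta_\ell^*\in\Q[\xi,\xi^{-1}]$ which agree with $\sigma_i,\theta_\ell$ modulo $1$ up to $O(b^{-6})$. Consider the conditions
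\begin{equation}\label{eq:tests}
\|\xi/R\|<\xi^{3m-p}/R,\qquad\|\sigma_i^*\|<\xi^{-2},\qquad\|\theta_\ell^*\|<\tfrac12\xi^{-3}.
\end{equation}

Suppose that a large $v$ satisfies them. The first gives $b\in R\Z$ with $|\xi-b|<\xi^{3m-p}$, so $c=v-b^p=O(b^{3m-1})$. The others then give the hypotheses of Lemma \ref{l:digits}. So $\mathcal E$ is solvable, provided $v$ exceeds a computable bound.

Conversely, let $z$ solve $\mathcal E$. Take $c=\sum z_ib^{3i}$ and $v=b^p+c$, with $b$ a large multiple of $R$. Then $\xi-b=O(b^{3m-2-p})$, and \eqref{eq:tests} holds by Lemma \ref{l:digits}. So arbitrarily large $v$ satisfy \eqref{eq:tests}.

Turn the conditions \eqref{eq:tests} into intervals by \eqref{eq:int}, and cut each interval into $\nu$ closed pieces of equal length. The endpoints lie in $\Q[\xi,\xi^{-1}]$ and are $O(v^2)$. Number all the pieces $j=1,2,\ldots$ and shift the $j$th by $jv^3$. For large $v$ we obtain disjoint intervals $[\alpha_j,\beta_j]\subset(0,\infty)$. Their lengths tend to $1/\nu$, and their mutual distances tend to infinity.

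For an endpoint $\gamma$, put
\[
\Pi_\gamma(v,x)=\prod_{\zeta^p=1}\bigl(x-\gamma(\zeta\xi)\bigr)\in\Q[v,v^{-1},x].
\]
For large $v$ and all real $x$, this has the sign of $x-\gamma(\xi)$. That is clear if $\gamma\in\Q[v,v^{-1}]$, since $p$ is odd. Otherwise, the highest term of $\gamma$ whose exponent is prime to $p$ makes $\gamma(\zeta\xi)$ nonreal for each $\zeta\ne1$, and these factors occur in conjugate pairs.

Multiply $\prod_j\Pi_{\alpha_j}\Pi_{\beta_j}$ by a positive integer and a power of $v$ to clear denominators. Then replace $v$ by $v+v_0$, where $v_0$ exceeds all the computable bounds above. Call the result $W\in\Z[v,x]$. It is nonpositive exactly on the intervals, and vanishes exactly at their endpoints. Therefore
\[
\mathcal E\text{ is solvable}\iff\exists v\,\forall x\,\exists y\quad y-W(v,x)=0,
\]
and all parallel branches have separation $1/\nu$. This completes the proof of Main Theorem \ref{m2}. \qed

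\begin{proof}[Proof of Main Theorem \ref{m1}]
For $g\in\Z[v,x,y]$, put $g^\sharp=g^2+x(u-1)^2$. Its witnesses are the pairs $(1,v)$ with $v$ a witness for $g$. Since $x$ is not a square in $\C[x]$, it has sections only where $u=1$, and these are the sections of $g$. So $\delta_e(g^\sharp)=\delta_e(g)$.

(a) By Theorem \ref{t:unif} with $r=d+1$, every witness lies in the finite set $\Gamma_0$. Compute $\Gamma_0\cap\N^2$ and apply the JST Theorem.

(b) If $\delta_2=0$, there are no parallel branches, so Main Theorem \ref{m2} gives the reduction to $\htp_\N(2)$. Conversely, for nonzero $g\in\Z[v,y]$ we have $\delta_0(g^\sharp)\le1$ and $\delta_1(g^\sharp)=0$, and $g^\sharp$ has a witness exactly when $g$ has a zero in $\N^2$. Now use \eqref{eq:big}.

(c) Condition $(*)$ is decided by one query to $\htp_\N(3)$, applied to the sum of the squares of the coefficients of $f$ in $x$. If it fails, the sentence is true. Otherwise apply Proposition \ref{p:main}, noting that $\htp_\N(2)$ is a special case of $\htp_\N(3)$.

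Conversely, write a nonzero $g\in\Z[u,v,y]$ as $g_0(u,v)g_1(u,v,y)$, where the coefficients of $g_1$ in $y$ have no common factor. They then have finitely many common zeros, so $\delta_1(g_1)=0$. The solvability of $g_1=0$ is thus an instance of our problem, and so is that of $g_0=0$ by the proof of (b).

(d) The true sentences are recursively enumerable by the JST Theorem. If $a_1=2$, the class contains the polynomials \eqref{eq:lines}. If $a_2\ge1$, it contains the polynomials $(y-W)^\sharp$. In both cases the halting problem reduces to it.

Finally, the zero set of \eqref{eq:lines} over the line $u=v$ is a surface whose fibers are unions of lines. These polynomials are therefore among the inputs in (R2), so (R2) is false.
\end{proof}

\section{Conclusion}

We have not settled $\htp_\N(3)$. Rojas conjectured that its decidability would make $\biggy_{\N,2}$ uncomputable \cite[Conjecture 2]{Roj00}. By \eqref{eq:big}, its decidability would make $\biggy_{\N,2}$ computable, so that conjecture is equivalent to the undecidability of $\htp_\N(3)$. The route he proposed was to reduce $\exists\exists\forall\exists$ to $\exists\exists\exists$. We have carried this out over $\Z$, and over $\N$ in case (c) of Main Theorem \ref{m1}. The undecidable families of section 5 lie outside both results, since they depend on sections that change sign.

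Two finer questions remain for $\exists\forall\exists$. First, sections of degree $1$ add nothing to $\htp_\N(2)$, while sections of large degree give undecidability. What is the least degree that does so? Second, our undecidable family varies along a polynomial arc. Can parallel branches cause undecidability when all nonconstant arcs are exponential? By \eqref{eq:int}, this leads to questions about the fractional parts of $c\,\omega^k$ for algebraic $c\notin\Q(\omega)$, which Lemma \ref{l:avoid} does not answer.

\end{document}
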